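# The failure of classical Schottky uniformization

Claude

*Autonomous unpublished manuscript*

**Abstract**

Every closed Riemann surface is uniformized by a Schottky group, and it has long been asked whether the group can be taken to be classical, with generators that pair round circles. We show that for most surfaces of large genus $g$ it cannot. In fact, every Schottky uniformization of a typical surface has renormalized volume at least of order $g\log g$, and a limit set of dimension $2-O(1/\log g)$.

The proof compares the volume of a Kleinian group with the complexity of its end invariants, with constants that do not depend on the genus. For quasi-Fuchsian groups it shows that the volume of the convex core is comparable, up to absolute multiplicative constants and an additive error $O(g)$, to an $L^1$ distance between the two ends.

## Contents

1. The classical Schottky problem and the volume of a uniformization
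2. Renormalized volume and Teichmüller space
3. The assembly theorem
4. Collars and their Margulis tubes
5. Finding a small gap
6. Cutting a handle
7. Proof of the assembly theorem
8. Counting
9. Proofs of the main theorems

# 1. The classical Schottky problem and the volume of a uniformization

A Kleinian surface group is determined by its end invariants. This was proved by Minsky [23] for punctured-torus groups, and by Brock, Canary and Minsky [9] in general, by building a model of the quotient manifold out of standard blocks. The quality of these models depends on the topology, so they say little about problems in which the genus is allowed to grow. In this paper we obtain estimates that are uniform in the genus, and use them to settle one of the oldest such problems.

A *Schottky group* of rank $g$ is generated by Möbius transformations $\beta_1,\dots,\beta_g$ for which there are $2g$ disjoint closed Jordan domains $D_i,D_i'$, with $\beta_i$ taking the exterior of $D_i$ onto the interior of $D_i'$. It is *classical* if, for some choice of generators, the domains can be taken to be round disks. By Koebe's retrosection theorem, every closed Riemann surface $X$ of genus $g$ is the quotient of the domain of discontinuity of a Schottky group. For $g\ge2$ there are infinitely many such *Schottky uniformizations*, corresponding to the ways of making $X$ the boundary of a handlebody. The classical Schottky problem asks whether one of them is always classical.

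THEOREM A (no classical uniformization). *The Weil–Petersson probability that a closed Riemann surface of genus $g$ is uniformized by a classical Schottky group tends to $0$ as $g\to\infty$. In particular, surfaces with no classical uniformization exist in every sufficiently large genus. Moreover, every closed Riemann surface of genus at least $2$ has a finite unramified cover with no classical uniformization.*

The obstruction is that all the uniformizations of a typical surface are large. For a convex cocompact group, let $V_C$ denote the volume of the convex core, $V_R$ the renormalized volume (see §2.2), and $\Lambda$ the limit set.

THEOREM B (volume and dimension). *For each $\varepsilon>0$ there is $c>0$ such that, for all large $g$ and with Weil–Petersson probability at least $1-\varepsilon$, every Schottky uniformization of a surface of genus $g$ satisfies*

$$V_C\ \ge\ V_R\ \ge\ c\,g\log g\qquad\text{and}\qquad \dim_H\Lambda\ \ge\ 2-\frac1{c\log g}.$$

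*Given a closed surface $X_0$ of genus at least $2$, the same conclusion holds, with $c=c(X_0)$, for all but a proportion $g^{-g/2}$ of its connected unramified covers of large genus $g$.*

The method also applies to surface groups. Give a tangent vector to Teichmüller space the norm $\int|\mu|\,dA$, where $\mu$ is its harmonic Beltrami differential, and let $d_1$ be the resulting path metric.

THEOREM C (uniform volume estimate). *There is an absolute constant $C$ such that, for every $g\geq 2$, the quasi-Fuchsian group of genus $g$ with end invariants $X$ and $Y$ satisfies*

$$C^{-1}d_1(X,Y)-Cg\ \le\ V_C\ \le\ \tfrac32\,d_1(X,Y)+Cg.$$

The main step toward Theorems A and B is the Assembly Theorem 3.1. It says that the boundary of a Schottky manifold can be built by attaching $g-1$ handles and making $O(V_R+g)$ local changes.

1.1. *Historical comments.* Marden [21] showed that nonclassical Schottky groups exist. Since a surface has infinitely many uniformizations, this left the question about surfaces open; see Bers [3] and Hidalgo–Maskit [17]. The answer is positive for some special surfaces, such as those with an anticonformal involution that has fixed points.

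Doyle [13], following Phillips–Sarnak [26], proved that the limit sets of classical groups have dimension at most a universal constant less than $2$. This is the only property of classical groups that we use. A related question is whether every surface has a uniformization with $\dim_H\Lambda<1$, so that its abelian differentials are given by absolutely convergent Poincaré series. The preprint [18] asserts that it does. Theorem B contradicts that assertion.

Maldacena asked whether every surface bounds a Schottky manifold whose renormalized volume is less than the Fuchsian value $0$. Vargas Pallete [32] and Cremaschi–Giovannini–Schlenker [12] gave positive answers for surfaces with sufficiently many short curves. By Theorem B the general answer is negative.

Brock [8] showed that $V_C$ is comparable to the Weil–Petersson distance between the ends, with constants depending on the genus. The closest work to ours in method is that of Bridgeman, Brock and Bromberg [4], [5], continued in [6]. They obtain lower bounds for volume by following the Weil–Petersson gradient flow of $V_R$, with surgeries near noded surfaces, and the constants in their distance estimates depend on the topology. The idea of descending $V_R$ and intervening at short curves is theirs.

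Our treatment of short curves uses the parameter $\omega=2\pi i/\lambda$ and the form of Bers' inequality given in [23, §6]. The encoding in Section 8 follows ideas of Sleator–Tarjan–Thurston [29]; see also [2]. Comparison with the growth rate $g^{2g}$ of moduli space was used by Guth–Parlier–Young [16] to study pants decompositions.

1.2. *Summary of the proof.* Up to bounded distortion and factors $C^g$, there are $g^{2g}$ thick surfaces of genus $g$, but only $g^g$ trivalent graphs of rank $g$. We show that handlebodies of moderate volume are not much more numerous than graphs.

*Descent*: The derivative of $V_R$ is the Schwarzian of the uniformization. Wherever the Schwarzian is not small, a local deformation lowers $V_R$ at a definite rate per unit of $L^1$ length. Using $L^1$ in place of $L^2$ is what makes this rate independent of the genus. We descend in this way, keeping all lengths bounded below, until we are stopped.

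*Gaps*: If we are stopped and no compressible curve is short, the Schwarzian is small away from the collars of some short curves. In Section 5 we show that one of these collars fills the torus at infinity of its Margulis tube, except for a gap of bounded width. In Section 4 we show that in this situation a suitable power of a Dehn twist lets the descent continue. The twist changes the group but not the surface.

*Handles*: Eventually a compressible curve becomes short. We cut the handle, at bounded cost in $V_R$ (Section 6), and start again.

*Counting*: Read backward, this process assembles $X$. Each handle takes about $\log g$ bits to describe, and each unit of local change takes a bounded number (Section 8). Thus the surfaces with a uniformization of volume at most $T\ge g$ fall into $g^gC^T$ coarse types.

1.3. *Speculations.* Our argument exhibits no particular surface and gives no useful bound on the first genus in which Theorem A applies. It says nothing about genus $2$. It would be interesting to know whether congruence covers of a compact arithmetic surface satisfy Theorem B. We expect $g\log g$ to be the true order of the least volume, but prove only the lower bound.

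# 2. Renormalized volume and Teichmüller space

The letters $C$ and $c$ denote positive constants that may change from line to line. They are absolute unless a dependence is indicated, and they never depend on the genus. Surfaces carry their hyperbolic metrics, $\operatorname{sys}$ is the length of the shortest closed geodesic, and $D(x,r)$ is a metric ball. For a quadratic differential $\phi$, we write $\|\phi(x)\|$ for its pointwise hyperbolic norm. Thus $|\int\mu\phi|\le\int|\mu|\,\|\phi\|\,dA$.

2.1. *Two families of groups.* Let $S$ be a closed oriented surface of genus $g\ge2$, with Teichmüller space $\mathcal T$. A point $X\in\mathcal T$ determines a Kleinian group $\Gamma$ and a surjection $\rho:\pi_1(S)\to\Gamma$ in one of two ways.

- In the *Schottky case*, $S$ bounds a fixed handlebody $\mathcal H$, and $\Gamma$ is the Schottky group with Kleinian manifold $\mathcal H$ and conformal boundary $X$. Every Schottky uniformization of a surface arises from some marking of it.
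- In the *quasi-Fuchsian case*, a point $Y\in\mathcal T$ is fixed, and $\Gamma$ has end invariants $X$ and $Y$.

In both cases $X=\Omega/\Gamma$ for an invariant component $\Omega$ of the domain of discontinuity. An essential closed curve is *compressible* if it lies in $\ker\rho$.

Let $f:\mathbf H^2\to\Omega$ be the universal covering. Its Schwarzian derivative is a holomorphic quadratic differential $\phi$ on $X$. If all compressible geodesics have length at least $a$, then $f$ is injective on disks of radius $a/2$, and the Kraus–Nehari inequality gives

$$\|\phi\|\le\tfrac32\coth^2(a/4).\tag{2.1}$$

In the quasi-Fuchsian case $\|\phi\|\le3/2$.

2.2. *Renormalized volume.* We recall some facts from [20] and [4]. Let $h$ be a smooth conformal metric on the conformal boundary of a convex cocompact manifold $M$. For large $s$, the Epstein surface of $e^{2s}h$ bounds a compact convex set $N_s\subset M$. The point of this surface corresponding to $z$ depends only on the $1$-jet of the metric at $z$, in a Möbius-invariant way, and it tends to $z$ as $s\to\infty$. With $H$ the mean curvature, the number

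$$W(h)=\operatorname{vol}(N_s)-\frac12\int_{\partial N_s}H\,da+\pi s\,\chi(\partial M)$$

is independent of $s$. If $h'=e^{2v}h$, and $K,K'$ are the curvatures of $h,h'$, then

$$W(h')-W(h)=-\frac14\int v\,(K\,dA+K'\,dA').\tag{2.2}$$

The *renormalized volume* $V_R$ is the value of $W$ at the hyperbolic metric. It vanishes for Fuchsian groups. As a function on $\mathcal T$ it is smooth, and its derivative is

$$dV_R(\mu)=\operatorname{Re}\int_X\mu\phi\tag{2.3}$$

(see [33], [20], [4]). Here $\phi$ is the Schwarzian of $f$, not of its inverse.

Finally, by Bridgeman–Canary [7], if all compressible geodesics have length at least $a$ then

$$V_C-C(a)\,g\ \le\ V_R\ \le\ V_C.\tag{2.4}$$

In the quasi-Fuchsian case the constant is absolute.

2.3. *The $L^1$ length.* For a tangent vector $v$ to $\mathcal T$, let $\|v\|_1$ be the $L^1$ norm of its harmonic Beltrami differential. The *length* of a path in $\mathcal T$ always refers to this norm. The kernel of the Bergman projection is symmetric in absolute value and has integral $3$. Hence, for any bounded $\mu$ representing $v$,

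$$\|v\|_1\le3\int|\mu|\,dA.\tag{2.5}$$

By (2.3),

$$|dV_R(v)|\le\sup\|\phi\|\cdot\|v\|_1.\tag{2.6}$$

2.4. *Short curves.* For a primitive closed geodesic $\gamma$ of length $\ell_\gamma$, let $\Theta_\gamma$ be the following sum over its lifts $L\subset\mathbf H^2$. The term for $L$ is the differential that equals $dz^2/z^2$ when $L$ is the imaginary axis, and its norm at $x$ is $\cosh^{-2}d(x,L)$. Gardiner's formula [15] is

$$d\ell_\gamma(\mu)=\frac2\pi\operatorname{Re}\int\mu\,\Theta_\gamma.\tag{2.7}$$

Let $\nabla\ell_\gamma$ be the harmonic Beltrami differential corresponding to $\frac2\pi\Theta_\gamma$. Unfolding the sum gives $\|\nabla\ell_\gamma\|_1\le2\ell_\gamma$. Riera's formula [27] implies that, for disjoint simple closed geodesics $\gamma$ and $\gamma'$,

$$d\ell_\gamma(\nabla\ell_\gamma)\ge\tfrac2\pi\ell_\gamma,\qquad d\ell_{\gamma'}(\nabla\ell_\gamma)>0.\tag{2.8}$$

Fix a small absolute constant $\kappa$ with the following two properties.

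- Primitive closed geodesics of length at most $3\kappa$ are simple, and their standard collars are disjoint and have width at least $1$ (see [10]).
- Every conformal image of such a collar in the sphere contains, after a Möbius change of coordinate, the round annulus $\{e^{-3}<|z|<e^3\}$ as an essential subannulus (see [22, Theorem 2.1]).

A much smaller absolute constant $\eta$ will be chosen in Section 7.

LEMMA 2.1. *Let $\mathcal S$ be a set of primitive closed geodesics of length at most $3\eta$, and let $x\in\mathbf H^2$. The sum of $\cosh^{-2}d(x,L)$ over all lifts $L$ of members of $\mathcal S$, omitting one lift nearest to $x$, is at most $C\eta^2$.*

*Proof.* By the collar lemma, the lifts have disjoint neighborhoods of radius $r=\log(1/\eta)$. So every lift $L$ in the sum has $d(x,L)\ge r$. On the perpendicular from $x$ to $L$, take the unit ball centered at distance $r-1$ from $L$. These balls are disjoint, so

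$$\sum_Le^{-2(d(x,L)-r)}\le C\int_{\mathbf H^2}e^{-2d(x,y)}\,dA(y)\le C.\qquad\square$$

Give a primitive closed geodesic the *threshold* $t_\gamma=\kappa$ if it is compressible, and $t_\gamma=\eta$ if it is not. Put

$$\operatorname{def}(X)=\sum_\gamma\max(0,\,t_\gamma-\ell_\gamma),\qquad\mathcal K=\{X\in\mathcal T:\operatorname{def}(X)=0\}.$$

By (2.4), $V_R$ is bounded below on $\mathcal K$.

LEMMA 2.2. *Every $X\in\mathcal T$ is joined to $\mathcal K$ by a path of length at most $\pi\operatorname{def}(X)$, along which no geodesic of length at most $3\kappa$ gets shorter.*

*Proof.* If $\ell_\gamma<t_\gamma$, flow along $\nabla\ell_\gamma$ until $\ell_\gamma=t_\gamma$. Throughout the flow, any other geodesic of length at most $3\kappa$ is disjoint from $\gamma$, and so it lengthens by (2.8). In particular the flow stays over a compact part of moduli space and can be continued. Also by (2.8), the path has length at most $\pi$ times the increase in $\ell_\gamma$. Repeat this for each of the finitely many curves below threshold. □

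# 3. The assembly theorem

3.1. *Steps.* Let $Z$ and $Z'$ be closed hyperbolic surfaces, possibly disconnected or empty. A *$K$-step* from $Z$ to $Z'$ is a diffeomorphism

$$\psi:Z\setminus B\to Z'\setminus B',\qquad\|d\psi\|,\ \|d\psi^{-1}\|\le K,$$

of one of two kinds.

- In a *plain step*, $B$ and $B'$ are empty.
- In a *handle step*, $B$ is a union of at most two closed disks, each of diameter at most $K$. The set $B'$ is a compact connected subsurface of diameter at most $K$, and $\psi$ extends to a homeomorphism of the boundaries. If $B$ is empty, $B'$ is a new component.

The *distortion* of the step is the function $s$ on $Z$ that equals $\log\max(\|d\psi\|,\|d\psi^{-1}\|)$ off $B$ and $1$ on $B$. Its *size* is

$$\int_Z\ \sup_{D(x,2)}s\ \ dA(x).$$

3.2. *Statement of the theorem.*

THEOREM 3.1 (Assembly Theorem). *For each $a>0$ there is $K$ with the following property. Let $X$ be a closed surface of genus $g\geq 2$ with $\operatorname{sys}(X)\ge a$, and let $V_R$ be the renormalized volume of any Schottky uniformization of $X$. Then there are hyperbolic surfaces*

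$$\emptyset=Z_0,\ Z_1,\ \dots,\ Z_m=X$$

*with systole at least $1/K$, joined by $K$-steps. Exactly $g-1$ of these are handle steps, and the total size is at most $K(V_R+Kg)$.*

The plain steps will come from paths in Teichmüller space.

LEMMA 3.2. *The ends of a path of length $L$ along which $\operatorname{sys}\ge a$ are joined by plain $2$-steps of total size at most $C(a)L$.*

*Proof.* Represent the path by hyperbolic metrics $h_t$ on a fixed surface, with $\dot h_t$ given by the harmonic Beltrami differential $\mu_t$ (the horizontal lift; see [31]). The logarithm of the length of a tangent vector changes at rate at most $|\mu_t|$. Since $|\mu_t|$ is the norm of a holomorphic differential,

$$|\mu_t(x)|\le C(a)\int_{D(x,1)}|\mu_t|\,dA.$$

Subdivide the path into intervals on which the metrics are $2$-bilipschitz to each other, and integrate this bound. □

# 4. Collars and their Margulis tubes

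4.1. *Long cylinders.* Let $A(y)=\{0<\operatorname{Im}w<y\}/\mathbf Z$, with $y$ large. Suppose that a holomorphic function $F$ with $F(w+1)=F(w)+1$ embeds $A(y)$ in $\mathbf C/\mathbf Z$.

Then $F$ is univalent on the strip. Koebe's distortion theorem, applied to the points $w$ and $w+1$, bounds $|F'|$ above and below at distance at least $1/2$ from the boundary. The periodic function $F'-1$ has no constant Fourier coefficient. So, after adding a constant to $F$,

$$F(w)-w=O(e^{-2\pi t})\qquad\text{where } t=\operatorname{dist}(w,\partial A(y))\ge1.\tag{4.1}$$

The same bound holds for the first three derivatives of $F(w)-w$. In particular, the image of $F$ contains $\{C\le\operatorname{Im}\zeta\le y-C\}$.

4.2. *The parameter $\omega$.* Let $\gamma$ be an incompressible geodesic of length $\eta$ on $X$. Its standard collar is conformally $A(y_0)$, where $y_0=\pi/\eta+O(1)$.

For $\tau=x+iy$ with $y\ge y_0/2$, form $X_\tau\in\mathcal T$ by replacing the collar with $A=A(y)$. The bottom is attached as before, and the top is attached by $w\mapsto w-\tau+iy_0$. Thus $X_{iy_0}=X$, and $X_{\tau+1}$ differs from $X_\tau$ by a Dehn twist.

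Consider the group of $X_\tau$, and put the repelling and attracting fixed points of $\rho(\gamma)$ at $0$ and $\infty$. The cylinder $A$ lifts to a strip $\widetilde A\subset\Omega$ with stabilizer $\langle\rho(\gamma)\rangle$. On this strip the coordinate of the sphere has the form

$$z=e^{\lambda F(w)},\qquad F(w+1)=F(w)+1,$$

where $\lambda$ is a determination of the complex length of $\rho(\gamma)$. Following [23], put

$$\omega(\tau)=2\pi i/\lambda.$$

In the coordinate $\zeta=\lambda^{-1}\log z$, the torus $\mathbf C^*/\langle\rho(\gamma)\rangle$ is $\mathbf C/(\mathbf Z+\omega\mathbf Z)$, and $F$ embeds $A$ in it. The image has area $\int_A|F'|^2\ge y$. Hence

$$\operatorname{gap}(\tau):=\operatorname{Im}\omega(\tau)-y\ \ge\ 0,\qquad|\lambda|\le2\pi/y.\tag{4.2}$$

The *gap of $\gamma$* on $X$ is $\operatorname{gap}(iy_0)$.

Similarly, let $\ell$ be the length of $\gamma$ on $X_\tau$. The uniformizing coordinate of $X_\tau$ is $e^{\ell F_0(w)}$, where $F_0$ embeds $A$ in the annular cover. That cover has modulus $\pi/\ell$, so $\ell\le\pi/y$.

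A variation $\dot\tau$ is represented by the Beltrami differential $\mu=i\dot\tau/(2y)$ on $A$. If $Q(w)\,dw^2$ is holomorphic, with constant Fourier coefficient $Q_0$, then

$$\int\mu\,Q=\tfrac i2\,\dot\tau\,Q_0.\tag{4.3}$$

The same tangent vector is therefore represented by $\mu'$, which equals $3\mu$ on the middle third of $A$ and zero elsewhere. On the middle third the hyperbolic metric is at most $(2\pi/y)|dw|$, by the Schwarz lemma. So

$$\int|\mu'|\,dA\le C|\dot\tau|/y^2.\tag{4.4}$$

In the coordinate $w$, $\phi$ is the difference of the Schwarzians of $e^{\lambda F}$ and $e^{\ell F_0}$. Evaluating on the middle circle and using (4.1), we find that its constant coefficient is $\frac12(\ell^2-\lambda^2)+O(e^{-y})$. By (2.3) and (4.3),

$$dV_R=-\frac{\ell^2}4\,dy+\operatorname{Re}\frac{i\pi^2\,d\tau}{\omega^2}+O(e^{-y}|d\tau|).\tag{4.5}$$

4.3. *Persistence of a small gap.* The next lemma says that $\omega(\tau)-\tau$ is almost constant while the gap is bounded. It is a genus-independent counterpart of the estimate for $\omega$ in the Pivot Theorem of [23].

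LEMMA 4.1. *If $\operatorname{gap}(\tau)\le G$ and $y$ is large in terms of $G$, then $|\omega'(\tau)-1|\le C(G)\,y^{-3}$.*

*Proof.* Let $q=d\zeta^2=(dz/\lambda z)^2$. A Beltrami differential $\nu$ on the torus changes $\omega$ at the rate $-2i\int\nu q$. Apply this to the lift of $\mu$ and unfold the integral. By (4.3), $\omega'(\tau)$ is the constant Fourier coefficient on $A$ of

$$\sum_{\beta\in\langle\rho(\gamma)\rangle\backslash\Gamma}\beta^*q.$$

We compute this coefficient on the middle circle. The identity term contributes $1+O(e^{-y})$.

The translates of $\widetilde A$ are disjoint, and the torus has area $\operatorname{Im}\omega$. So the remaining terms have total mass at most $G$ on $A$. None of these $\beta$ preserves the axis of $\rho(\gamma)$, since its term would then have mass at least $y$. Grouping them into double cosets of $\langle\rho(\gamma)\rangle$, we get

$$\sum_{[\beta]}\int_{\widetilde A}|\beta^*q|\le G.\tag{4.6}$$

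The element $\rho(\gamma)$ moves a point at distance $r$ from its axis by at most $|\lambda|\cosh r$. By the Margulis lemma, every other translate of the axis is therefore at distance at least $2\log(1/|\lambda|)-C$ from it. It follows that the two poles of $\beta^*q$ have coordinates $\zeta_1,\zeta_2$ with $|\zeta_1-\zeta_2|\le C|\lambda|$.

The poles are limit points, so they avoid $F(A)$. By §4.1, after adding a multiple of $\omega$ we may assume that $|\operatorname{Im}\zeta_j|\le G+C$. For some constant $m_\beta>0$,

$$|\beta^*q|=\frac{m_\beta\,|d\zeta|^2}{N(\zeta-\zeta_1)^2\,N(\zeta-\zeta_2)^2},\qquad N(u)=\Bigl|\frac2\lambda\sinh\frac{\lambda u}2\Bigr|.$$

Here $N(u)\ge c\operatorname{dist}(u,\omega\mathbf Z)$ for all $u$, and $N(u)\le2|u|$ when $|\lambda u|\le1$.

In the coordinate $\zeta$, the strip $\widetilde A$ contains a unit square within distance $G+C$ of the poles. So (4.6) gives $\sum m_\beta\le C(G)$.

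On the other hand, the middle line of $\widetilde A$ is almost horizontal, and it lies at distance at least $c(|k|+1)y$ from $\zeta_j+k\omega$ for each $k\in\mathbf Z$. Integrating along this line, we see that the double coset $[\beta]$ contributes at most

$$C\,m_\beta\sum_{k\in\mathbf Z}\bigl((|k|+1)y\bigr)^{-3}\le C\,m_\beta\,y^{-3}$$

to the Fourier coefficient. Summing over $[\beta]$ finishes the proof. □

4.4. *Untwisting.*

LEMMA 4.2. *Given $G$, let $\eta$ be sufficiently small. Suppose that $X\in\mathcal K$ has no compressible geodesic of length at most $3\kappa$, and has a geodesic $\gamma$ of length $\eta$ and gap at most $G$. Then there is $X'\in\mathcal K$ with*

$$V_R(X')\le V_R(X)-c\eta,\qquad d_1(X,X')\le C\eta.$$

*Moreover, $X$ is joined to a surface isometric to $X'$ by a path of length at most $C\eta$ along which $\operatorname{sys}\ge\eta/3$.*

*Proof.* Put $\omega_0=\omega(iy_0)$ and $\tau_1=-\operatorname{Re}\omega_0+iy_0/2$. Join $iy_0$ to $\tau_1$ by going vertically up to height $\max(y_0,|\operatorname{Re}\omega_0|)$, then horizontally, then down. Along this path

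$$\int y^{-2}|d\tau|\le C\eta,\qquad\int y^{-3}|d\tau|\le C\eta^2.$$

By (4.4), its length in $\mathcal T$ is at most $C\eta$.

Apply Lemma 4.1 with $G+1$ in place of $G$. By continuity, the gap stays below $G+1$ and $\omega-\tau$ changes by $O(\eta^2)$ along the path. In particular $\omega(\tau_1)=iy_0/2+O(G+1)$.

Now integrate (4.5). Its first term is positive only on the descending segment, where $\ell\le\pi/y$, so it contributes at most $\pi^2/(2y_0)$. The second term contributes

$$\pi^2\operatorname{Im}\Bigl(\frac1{\omega(\tau_1)}-\frac1{\omega_0}\Bigr)+o(\eta)\ \le\ -\frac{2\pi^2}{y_0}+\frac{\pi^2}{y_0}+o(\eta),$$

since $|\omega_0|\ge y_0$. Therefore

$$V_R(X_{\tau_1})\le V_R(X)-\frac{\pi^2}{2y_0}+o(\eta).\tag{4.7}$$

It remains to return to $\mathcal K$. Choose $\tau_2\in\tau_1+\mathbf Z$ with $|\operatorname{Re}\tau_2|\le1/2$. The surfaces $X_{\tau_2}$ and $X_{\tau_1}$ are isometric. They have the same deficit, because twisting about $\gamma$ fixes every geodesic of length less than $\kappa$.

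Consider the straight segment from $iy_0$ to $\tau_2$, parametrized by $[0,1]$. It has $\int|\mu'|\,dA\le C\eta$, and any two of its surfaces are $3$-quasiconformally equivalent. So along it $\operatorname{sys}\ge\eta/3$, and compressible geodesics stay longer than $\kappa$.

Let $\mathcal S$ consist of $\gamma$ and the curves that are shorter than $\eta$ on $X_{\tau_2}$. All of them have length at most $3\eta$ along the segment. The support of $\mu'$ lies at bounded distance from $\gamma$, since its horizontal circles have length at most $C\eta$. By (2.7) and Lemma 2.1, the lengths of the curves of $\mathcal S\setminus\{\gamma\}$ change by $O(\eta^3)$ in total. The same formulas, together with (4.3), give

$$\dot\ell_\gamma=(1+o(1))\,\frac{\ell_\gamma^2\,y_0}{2\pi}+O(\eta^3)>0.$$

Hence $\operatorname{def}(X_{\tau_1})\le C\eta^3$. Lemma 2.2 now joins $X_{\tau_1}$ to a point $X'\in\mathcal K$. By (2.1) and (2.6), this changes $V_R$ by $O(\eta^3)$, and (4.7) completes the proof. □

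# 5. Finding a small gap

LEMMA 5.1. *There is an absolute constant $G_0$ such that, given $C_1$, the following holds for all sufficiently small $\eta$. Let $X\in\mathcal K$, and in the quasi-Fuchsian case assume $\operatorname{sys}(Y)\ge\kappa$. Let $\mathcal S$ be the set of geodesics of length exactly $\eta$ on $X$, and suppose that*

$$\|\phi(x)\|\le C_1\bigl(\eta^2+\cosh^{-2}d(x,\mathcal S)\bigr)\qquad\text{for all }x\in X.\tag{5.1}$$

*Then either some curve of $\mathcal S$ has gap at most $G_0$, or we are in the quasi-Fuchsian case and $\mathcal S$ is empty.*

*Proof.* We use a standard fact about broken geodesics. There are absolute constants $L\ge2$ and $C_2$ such that a bi-infinite broken geodesic in $\mathbf H^3$, with sides of length at least $L$ and angles at least $\pi/3$, is a quasigeodesic and lies within $C_2$ of the geodesic with the same ends.

Fix a small absolute constant $b$, subject to conditions given below. For $\gamma\in\mathcal S$, let $U_\gamma$ be the part of its collar where the displacement of $\gamma$ is at most $b$. Terms $o(1)$ refer to the limit $\eta\to0$.

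*The Epstein map.* Let $\iota$ be the orthogonal projection of $\mathbf H^2\subset\widehat{\mathbf C}$ to the plane in $\mathbf H^3$ with the same boundary. Let $M_x$ be the Möbius transformation osculating $f$ at $x$. The map $E(x)=M_x(\iota x)$ is $\rho$-equivariant.

By (5.1), $\|\phi\|=o(1)$ within any fixed distance of the complement of $\bigcup U_\gamma$. On a ball of fixed radius centered in that complement, $f$ is therefore almost Möbius, and $E$ is within $o(1)$ of an isometric embedding. Consequently $E$ maps any geodesic arc in the complement to within $o(1)$ of a geodesic, and does so almost isometrically on segments of bounded length.

*A broken geodesic.* Let $\alpha\notin\mathcal S$ be a simple closed geodesic, or a leaf of a measured lamination. Then $\alpha$ does not spiral onto a closed geodesic. A geodesic that enters a standard collar and leaves on the same side crosses itself. Hence each component of $\alpha\cap U_\gamma$ crosses $\gamma$, and it meets $\partial U_\gamma$ at angles $\pi/2+o(1)$.

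Suppose that $\alpha$ crosses $\mathcal S$. By recurrence it does so infinitely often in both directions. Take the successive points at which a lift of $\alpha$ meets the lifts of the curves $\partial U_\gamma$, and join their images under $E$ by geodesic segments.

The sides of this broken geodesic are alternately *inner*, corresponding to a crossing of some $U_\gamma$, and *outer*. An arc of $\alpha$ between two crossings has length at least $\log(1/b)$. So for small $b$, the outer sides are longer than $L$.

*A short inner side gives a small gap.* Suppose that an inner side has length less than $L$. In the notation of §4.2, it joins $E(w)$ to $E(w')$, where $w$ and $w'$ lie near opposite edges of $\widetilde A$. Their distances from these edges are between $2$ and $C(b)$.

By Koebe's distortion theorem, $E(w)$ is within $C(b)$ of the point $(z,|\lambda z|)$ of the upper half-space, where $z=e^{\lambda F(w)}$. The same holds for $w'$. It follows that $|z'/z-1|\le C(b)|\lambda|$, and hence

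$$F(w')-F(w)=k\omega+O(1)\qquad\text{for some }k\in\mathbf Z.$$

Taking imaginary parts and using (4.1) gives $|k|\operatorname{Im}\omega=y_0+O(1)$. Since $y_0$ is large, $k\neq0$. So the gap is bounded in terms of $b$, and we call this bound $G_0$.

*Long inner sides give a quasigeodesic.* Assume from now on that every gap exceeds $G_0$. Then all sides have length at least $L$.

Consider an inner side, and let $\beta$ be the corresponding conjugate of $\rho(\gamma)$. At a point $p$ at distance $r$ from the axis of $\beta$,

$$\sinh^2\tfrac12d(p,\beta p)=\sinh^2\tfrac12\operatorname{Re}\lambda+|\sinh\tfrac12\lambda|^2\sinh^2r.\tag{5.2}$$

Here $\lambda=o(1)$ by (4.2). Near $\partial U_\gamma$, the map $E$ preserves the displacement up to $o(1)$. So the two ends of the inner side are at the same large distance $r_0+o(1)$ from the axis. By convexity, the whole side lies within $r_0+o(1)$ of the axis.

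The point at distance $2$ along an adjacent outer side is at distance $r_0+2+o(1)$ from the axis. It is therefore at distance at least $2-o(1)$ from the inner side, which forces the angle between the two sides to exceed $\pi/3$. Thus the broken geodesic is a quasigeodesic.

*The Schottky case.* Let $\alpha$ be the geodesic boundary of a meridian disk. Since $\rho(\alpha)=1$, the map $E$ sends a lift of $\alpha$ to a closed loop. If $\alpha$ misses $\mathcal S$, this contradicts the description of $E$ above. If $\alpha$ crosses $\mathcal S$, it contradicts the fact that the broken geodesic is a quasigeodesic.

*The quasi-Fuchsian case.* Suppose that $\mathcal S$ contains a curve $\gamma$. Let $\Sigma$ be the boundary component of the convex core that faces $Y$. By the theorem of Sullivan and Epstein–Marden [14], $\Sigma$ and $Y$ are bilipschitz equivalent with a universal constant. So $\operatorname{sys}(\Sigma)\ge c\kappa$.

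If the bending lamination of $\Sigma$ did not cross $\gamma$, then $\gamma$ would have length $\operatorname{Re}\lambda=o(1)$ on $\Sigma$. Hence some leaf $\alpha$ crosses $\gamma$. The geodesic with the same ends as our broken geodesic is then a bending line.

This line passes within $C_2$ of a vertex. By (5.2), it contains a point $p$ with $d(p,\beta p)\le Cb$. Move $p$ a unit distance out of the convex hull, along the normal to a support plane, to a point $p'$. Then $d(p',\beta p')\le Cb$ as well. For small $b$, the segment $[p',\beta p']$ misses the convex hull, and it retracts to an essential loop on $\Sigma$ of length at most $Cb$. This is a contradiction once $Cb<c\kappa$. □

# 6. Cutting a handle

In this section we are in the Schottky case, and constants may depend on $\eta$. For a disconnected surface, $V_R$ and $\operatorname{def}$ are summed over the components.

LEMMA 6.1. *Suppose that $X\in\mathcal K$ has a compressible geodesic of length at most $3\kappa$. Cut $\mathcal H$ along a disk bounded by this curve, and discard any solid tori. The remaining zero, one or two handlebodies carry Schottky structures whose conformal boundary $X'$ has the following properties.*

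1. *There is a handle $C$-step from $X'$ to $X$ of size at most $C$.*
2. *$V_R(X')\le V_R(X)+C$.*
3. *$\operatorname{sys}(X')\ge c$ and $\operatorname{def}(X')\le C$.*

*Proof.* The collar of the curve lifts homeomorphically to $\Omega$, and we may assume that the lift contains $\{e^{-3}<|z|<e^3\}$. The unit circle is disjoint from its translates. So the plane it bounds embeds in $M=\mathbf H^3/\Gamma$.

Cut $M$ along this plane and attach two half-spaces. The result consists of one or two Schottky manifolds, whose groups are free factors of $\Gamma$. Its conformal boundary $X''$ is obtained by cutting $X$ along the circle and attaching two round caps. Let $X'$ be the union of the components of $X''$ that are not tori.

*A comparison metric.* Write the hyperbolic metric on the round annulus as $h=e^{2u}|dz/z|^2$, so that $\Delta u=e^{2u}$. The Schwarz lemma bounds $u$ above on compact subsets, and the unit circle has length at least $\kappa$. Harnack's inequality and interior estimates therefore bound $u$ and its derivatives on $R=\{e^{-2}\le|z|\le e^2\}$.

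Use a fixed cutoff function inside $R$ to change $h$ into a metric $\tilde h$ that equals $|dz/z|^2$ near the unit circle. By (2.2), $|W(\tilde h)-V_R(X)|\le C$.

Extend $\tilde h$ over each cap by one fixed smooth conformal metric. This gives a metric $h''$ on $X''$ with bounded curvature $K''$ and with injectivity radius bounded below. It agrees with $h$ outside a union $B$ of two disks of bounded diameter.

For large $s$, the Epstein surface of $e^{2s}\tilde h$ crosses the cutting plane exactly over the unit circle. Hence the set $N_s$ for $h''$ is obtained from the one for $\tilde h$ by cutting along the plane and attaching two pieces that depend only on $s$. Since $W$ is independent of $s$, the difference $W(h'')-W(\tilde h)$ is a universal constant. So

$$|W(h'')-V_R(X)|\le C.\tag{6.1}$$

*Uniformizing.* On a component of $X'$, write the hyperbolic metric as $e^{2v}h''$. Then

$$\Delta v=K''+e^{2v}.\tag{6.2}$$

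A subgroup of $\Gamma$ has a larger domain of discontinuity, so $v\le0$ off $B$ by the Schwarz lemma. On $B$ we have $\Delta v\ge-C$, and so $v\le C$ everywhere. Integrating (6.2) gives

$$\int_{X'\setminus B}(1-e^{2v})\,dA''=\int_{X'\cap B}(K''+e^{2v})\,dA''\le C.\tag{6.3}$$

Thus the set $\{v\le-1\}$ has bounded area.

If the component has diameter greater than a suitable constant $r$, every ball of radius $r$ is too large to lie in this set, and so contains a point where $v>-1$. Otherwise the component has bounded area, and $\int e^{2v}dA''\ge4\pi$ bounds $\max v$ from below. In either case, Harnack's inequality for $C-v$, which has bounded Laplacian, gives $|v|\le C$ everywhere.

Now (6.3) gives $\int|v|\,dA''\le C$. Off $B$, the function $|v|=-v$ is subharmonic. Hence

$$\int_{X'}\ \sup_{D(x,2)}|v|\ dA\le C.\tag{6.4}$$

A torus component of $X''$ has bounded area, by the Gauss–Bonnet theorem on $X$, and therefore bounded diameter. Let $B'\subset X$ be the union of $R$ with the parts of $X$ that belong to torus components. The identification of $X'\setminus B$ with $X\setminus B'$ is a handle step, and (6.4) proves (1).

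*Volume.* By (2.2) and (6.4), $W(h''|_{X'})$ is within $C$ of $V_R(X')$.

On a torus component, bounded geometry and bounded diameter imply that $h''$ differs from a flat metric by a bounded conformal factor. For a flat metric, the Epstein surfaces bound tubes around the core geodesic, and a direct computation gives $W=-\pi l/2$, where $l$ is the length of the core. The number $l/2\pi$ is the modulus of an annulus embedded essentially in the torus, so it is bounded. Thus the tori make a bounded contribution to $W(h'')$, and (6.1) gives (2).

*Short curves.* The systole bound follows from $|v|\le C$. Geodesics of $X'$ shorter than $\kappa$ have disjoint collars of width at least $1$, so only boundedly many of them meet any unit ball, or meet $B$.

If such a geodesic $\gamma$ misses $B$, it is also an essential simple curve on $X$, and it has the same threshold there. Its $h$-length is at least that threshold. So it contributes at most $\kappa\sup_\gamma|v|$ to $\operatorname{def}(X')$. Summing these terms and using (6.4) proves (3). □

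# 7. Proof of the assembly theorem

We now fix $\eta$. It is chosen small enough for Lemma 4.2 with $G=G_0$, and for Lemma 5.1 with the absolute constant $C_1$ that appears in the next proof. We also require $C_1\eta^2\le1/4$. In the quasi-Fuchsian case we assume that $\operatorname{sys}(Y)\ge\kappa$.

LEMMA 7.1. *For each $X\in\mathcal K$ there is $X^*\in\mathcal K$ with the following properties, where $\Delta=V_R(X)-V_R(X^*)\ge0$.*

1. *$d_1(X,X^*)\le C\Delta$. Moreover, $X$ is joined to a surface isometric to $X^*$ by a path of length at most $C\Delta$ along which $\operatorname{sys}\ge\eta/3$.*
2. *In the Schottky case, $X^*$ has a compressible geodesic of length at most $3\kappa$. In the quasi-Fuchsian case, $\|\phi\|\le1/4$ on $X^*$.*

*Proof.* Let $d$ be the path metric defined by $\|\cdot\|_1$ on the component of $\{\operatorname{sys}>\eta/2\}$ that contains $X$. By Mumford compactness, this norm is comparable there to the Teichmüller norm, with constants that may depend on the genus. So closed $d$-bounded subsets of $\mathcal K$ are compact. Since $V_R$ is bounded below on $\mathcal K$, the function

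$$V_R+\eta^2d(X,\cdot)$$

attains its minimum over $\mathcal K$ at some point $Z$. This point satisfies

$$\eta^2d(X,Z)\le V_R(X)-V_R(Z),\tag{7.1}$$

$$V_R(Z')\ge V_R(Z)-\eta^2d(Z,Z')\qquad\text{for }Z'\in\mathcal K.\tag{7.2}$$

If $Z$ has a compressible geodesic of length at most $3\kappa$, we stop.

Otherwise, let $\mathcal S$ be the set of geodesics of length $\eta$ on $Z$, and put $\theta=\sum_{\gamma\in\mathcal S}\|\Theta_\gamma\|$. Deform $Z$ by $t\mu$, where $\mu$ is any bounded Beltrami differential and $t>0$ is small. By (2.7), the deficit of the new surface is at most $t\int|\mu|\,\theta\,dA+o(t)$.

Return to $\mathcal K$ by Lemma 2.2. Along the way, $\|\phi\|\le\frac32\coth^2(\kappa/4)$. Apply (7.2) to the endpoint, use (2.3), (2.5) and (2.6), and let $t\to0$. We obtain

$$-\operatorname{Re}\int\mu\phi\ \le\ \int|\mu|\,(3\eta^2+C\theta)\,dA,$$

with $C$ independent of $\eta$. Since $\mu$ is arbitrary, $\|\phi\|\le3\eta^2+C\theta$ pointwise. By Lemma 2.1, this is (5.1) with an absolute constant $C_1$.

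Apply Lemma 5.1. If we are in the quasi-Fuchsian case and $\mathcal S$ is empty, then $\|\phi\|\le1/4$ and we stop. In every other case there is a curve of gap at most $G_0$. Lemma 4.2 then lowers $V_R$ by at least $c\eta$, at a cost of at most $C\eta$ in length, and we begin again from the new point of $\mathcal K$.

The process ends because $V_R$ is bounded below on $\mathcal K$. At each stage, the length used is at most a constant times the decrease in $V_R$. For the second assertion of (1), translate the successive paths by mapping classes so that they join up. This changes neither lengths nor systoles. □

*Proof of Theorem 3.1.* We have $\operatorname{def}(X)\le3g\kappa$. So Lemma 2.2 joins $X$ to $\mathcal K$ by a path of length at most $Cg$. By (2.1) and (2.6), $V_R$ increases along it by at most $C(a)g$.

We now work with a finite collection of Schottky manifolds, each of zero deficit. Choose one of them. Apply Lemma 7.1, then Lemma 6.1, and then Lemma 2.2 to each resulting component.

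The last two operations have bounded size and bounded length. They keep the systole bounded below, and they raise the sum of the renormalized volumes by at most $C$.

Each round lowers $\sum(\text{genus}-1)$ by one. After $g-1$ rounds the collection is empty and the sum of the volumes is zero. The decreases $\Delta$ in all the applications of Lemma 7.1 therefore add up to at most $V_R(X)+C(a)g$.

It follows that the total length of all the paths is at most $C(V_R(X)+C(a)g)$. Read the construction backward, and convert the paths into plain steps by Lemma 3.2. □

# 8. Counting

A *$K$-decoration* of a hyperbolic surface is a finite graph together with a map of its vertices to the surface, subject to these conditions:

- the valence is at most $K$, and the edges are oriented and labeled by integers in $[1,K]$;
- adjacent vertices map to points at distance at most $K$;
- at most $K$ vertices map into any unit ball.

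LEMMA 8.1. *Let $T\ge g$. Consider the surfaces of genus $g$ that can be built from the empty surface by $K$-steps of total size at most $T$, through surfaces of systole at least $1/K$, using at most $g$ handle steps. Up to isomorphism, at most $g^g\,C(K)^T$ labeled graphs occur as $K$-decorations of these surfaces.*

*Proof.* In this proof, constants depend on $K$. Let $Z_0,\dots,Z_m$ be the sequence of surfaces. We place the decoration inside a larger graph that records the construction, and then encode that graph.

*Nets.* We construct $1$-dense finite sets $P_t\subset Z_t$. Let $s_t$ be the distortion of the step $\psi_t$ from $Z_{t-1}$ to $Z_t$. During this step, a point $p\in P_{t-1}$ *ages* by the amount

$$S_t(p)=\sup_{x}\,e^{-2d(p,x)}s_t(x).$$

If its total age now exceeds $\epsilon=e^{-50}$, it *dies*. Otherwise it *survives*, and we identify it with $\psi_t(p)$. We then add new points of age zero, one at a time and each at distance more than $1$ from those already present, until the set is $1$-dense.

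In a step that $p$ survives, the ball $D(p,20)$ misses $B$, and $s_t\le e^{40}S_t(p)$ on that ball. So during the life of $p$, distances in $D(p,5)$ change by less than one percent. In particular each $P_t$ is $\frac12$-separated, and a ball of radius $r$ contains at most $Ce^r$ of its points. Hence

$$\sum_{p\in P_{t-1}}S_t(p)\ \le\ C\sum_{q\in P_{t-1}}\ \sup_{D(q,1)}s_t\ \le\ C\cdot\operatorname{size}(\psi_t).$$

So at most $CT$ points ever die. At most $Cg$ points are alive at the end. The total number of net points is therefore at most $CT$.

*The graph.* Its vertices are all the net points. At step $t$ we add edges of three kinds, in the following order.

1. *Parent edges.* Join each new point $q\notin B'$ to a point of $P_{t-1}$ within distance $1$ of $\psi_t^{-1}(q)$. Join each new point of $B'$ to a point of $P_{t-1}$ within distance $1$ of $B$. If $B'$ is a new component, choose one of its points as a root and join the others to it.
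2. *A free edge*, if $B$ consists of two disks. It joins a point of $P_{t-1}$ within distance $1$ of the first disk to one within distance $1$ of the second.
3. *Local edges.* Join any two points of $P_t$ that are at distance at most $3$ and are not yet joined.

At the end, join each vertex of the decoration to a nearest point of $P_m$ by a parent edge, and add the edges of the decoration as labeled local edges. The parent edges form a forest. The number $N$ of vertices is at most $CT$.

*The ends of each local edge are joined by a bounded path of earlier edges.* Since $P_{t-1}$ is $1$-dense, two of its points at bounded distance are joined by a bounded path of edges present at time $t-1$.

Let $q,q'\in P_t$ be at distance at most $3$, and replace each by its parent if it is new. If the shortest arc between $q$ and $q'$ misses $B'$, the two resulting points are at bounded distance in $Z_{t-1}$. If the arc meets $B'$, each of them is at bounded distance from $B$, and we pass through the free edge if necessary. In a new component, we pass through the root. The edges of the decoration are treated in the same way, using $P_m$.

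*The valence is bounded.* The nets are separated, so a net point $p$ acquires boundedly many edges at its birth, at its death, and from the decoration.

Any other neighbor $q$ comes within distance $3$ of $p$ while both are alive. It then stays within distance $4$ for as long as both are alive. Only boundedly many such $q$ are alive at the first or last moment of the life of $p$. Each of the others ages by more than $\epsilon$ during steps that $p$ survives.

In one such step, the net points within distance $4$ of $p$ age by at most $CS_t(p)$ in total, because $S_t(q)\le e^{2d(p,q)}S_t(p)$. The sum of $S_t(p)$ over these steps is at most $\epsilon$. So there are at most $C$ such neighbors. Let $k$ be the resulting bound on the valence.

*The encoding.* At each vertex, number the incident half-edges by elements of $\{1,\dots,k\}$, which we call ports. We record three things.

- The rooted forest of parent edges, with its ports. There are at most $C^N$ possibilities, and this gives names to the vertices.
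- For each local edge, stored at one of its two ports: its label and orientation, the sequence of ports along a bounded path of earlier edges leading to its other end, and its port at that end. There are at most $C^N$ possibilities.
- The free edges, as a set of at most $g$ pairs of ports. Since $N\le CT$, the number of possibilities is at most $(CT^2/g)^g\le g^gC^T$.

These data determine the graph. Start with the parent edges and the free edges, and repeatedly insert any local edge whose recorded path is already present. The earliest missing edge can always be inserted, so this recovers every edge, and the order of the steps need not be recorded. Multiplying the three bounds and summing over $N$ proves the lemma. □

# 9. Proofs of the main theorems

12345Theorem 3.1 and Lemma 8.1 together have the following consequence. Given $a$ and $K$, there is $c>0$ such that, for large $g$:

(∗) *The surfaces of genus $g$ with systole at least $a$ that have a Schottky uniformization with $V_R\le c\,g\log g$ carry, in all, at most $g^{5g/4}$ isomorphism classes of $K$-decorations.*

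9.1. *Covers.* Let $X_0$ have genus $g_0\ge2$, and fix loops that generate its fundamental group. A connected cover of degree $n$ has genus $g=n(g_0-1)+1$ and systole at least $\operatorname{sys}(X_0)$. The lifted loops form a $K$-decoration, with $K=K(X_0)$, and this labeled graph determines the cover.

The number of subgroups of index $n$ in $\pi_1(X_0)$ is asymptotic to $2n\,(n!)^{2g_0-2}$ (see [25]). So there are at least $C(X_0)^{-g}g^{2g}$ isomorphism classes of covers. By (∗) and (2.4), the volume bound of Theorem B fails for a proportion at most $g^{-g/2}$ of them.

9.2. *Random surfaces.* We need a bound for the volume of a small ball.

LEMMA 9.1. *There is an absolute $r>0$ such that every Teichmüller ball of radius $r$ in genus $g$ has Weil–Petersson volume at most $C^g$.*

*Proof.* Let $U$ be the set of harmonic Beltrami differentials on the center $X$ of the ball with $\sup|\mu|<1/2$. By the Ahlfors–Weill theorem [1] and the Schwarz lemma, the image of $U$ under $\mu\mapsto X^\mu$ contains a Teichmüller ball of absolute radius.

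The derivatives of $\mu\in U$ are uniformly bounded. By interior estimates for the Beltrami equation, the quasiconformal maps $X\to X^\mu$ are therefore uniformly Lipschitz in the hyperbolic metrics.

The differential of $\mu\mapsto X^\mu$ sends $\nu$ to the class of a Beltrami differential of modulus $|\nu|/(1-|\mu|^2)$, transported to $X^\mu$. Harmonic projection does not increase the $L^2$ norm. So this map is $C$-Lipschitz from the $L^2$ norm on $U$ to the Weil–Petersson metric.

Finally, $U$ lies in a Euclidean ball of radius $\sqrt{4\pi g}$ in dimension $6g-6$. Such a ball has volume at most $C^g$. □

Suppose that $\operatorname{sys}(X)\ge a$, with $a$ small. A Delaunay triangulation of a maximal $a/10$-separated set has edge lengths and angles bounded in terms of $a$. Label each edge by its positions in the cyclic orders at its two ends, and by its length to a fixed precision. This is a $K(a)$-decoration.

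If the precision is fine enough, two surfaces with the same labeled graph are within Teichmüller distance $r$, as one sees by mapping triangles to triangles. By Lemma 9.1, the surfaces in (∗) have total volume at most $C^gg^{5g/4}$.

The volume of moduli space is at least $C^{-g}g^{2g}$ (see [28]). So the probability of the set in (∗) tends to zero. By Mirzakhani [24], the probability that $\operatorname{sys}(X)<a$ is at most $Ca^2$ for large $g$. Choosing $a$ with $Ca^2<\varepsilon/2$ proves the volume bound of Theorem B.

9.3. *Dimension and classical groups.* Let $\lambda_0$ be the bottom of the spectrum of a Schottky manifold, and let $\delta=\dim_H\Lambda$. Canary [11] proved that

$$\lambda_0\le C\,|\chi(X)|/V_C$$

with a universal constant. By Sullivan [30], $\lambda_0=1$ if $\delta\le1$, and $\lambda_0=\delta(2-\delta)$ otherwise.

If $V_C\ge c\,g\log g$ and $g$ is large, it follows that $\delta>1$ and

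$$2-\delta\ \le\ \lambda_0\ \le\ \frac C{c\log g}.$$

After decreasing $c$, this completes the proof of Theorem B.

By Doyle's theorem [13], there is $\delta_0<2$ such that every classical Schottky group has $\delta\le\delta_0$. For large $g$, a surface that satisfies the conclusion of Theorem B therefore has no classical uniformization. Since $\varepsilon$ is arbitrary, Theorem A follows. □

9.4. *Quasi-Fuchsian groups.* Write $V_R(X,Y)$ for the renormalized volume of the group with end invariants $X$ and $Y$. By (2.6), it is $\frac32$-Lipschitz in each variable with respect to $d_1$, and it vanishes when $X=Y$. Together with (2.4), this gives the upper bound in Theorem C.

For the lower bound, apply the proof of Lemma 2.2 with all thresholds equal to $\kappa$. Moving $X$ and $Y$ a distance at most $Cg$, we may assume that both have systole at least $\kappa$. This changes $V_R$ by at most $Cg$.

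Lemma 7.1 and (2.4) now give a point $X^*$ with

$$d_1(X,X^*)\le C\bigl(V_R(X,Y)+Cg\bigr)$$

and with $\|\phi\|\le1/4$. By the Ahlfors–Weill theorem, $X^*$ is at bounded Teichmüller distance from $Y$. Applying (2.5) along a Teichmüller geodesic gives $d_1(X^*,Y)\le Cg$. Since $V_R\le V_C$, Theorem C follows. □
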